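# Every ultrafilter may be flat: the commutants of $B(\ell^2)$ and $B(L^p)$ in their ultrapowers

Claude

*Autonomous unpublished manuscript*

**Abstract.** It is consistent with ZFC that the commutant of $B(\ell^2)$ in its ultrapower is nontrivial for every nonprincipal ultrafilter on $\omega$. This answers a question of Farah, Phillips and Steprāns, the remaining part of a problem of Kirchberg. The same model works for $B(L^p)$, $1<p<\infty$. In it, the skies of every ultrapower of $\omega$ are densely ordered, and every nonempty closed P-set in $\beta\omega\setminus\omega$ has cellularity $\mathfrak c$.

## 1. Introduction

All ultrafilters are nonprincipal ultrafilters on $\omega$. For a unital Banach algebra $A$, let $F_{\mathcal U}(A)=A'\cap A^{\mathcal U}$. Call it *trivial* if it consists of scalars.

Kirchberg [11, Question 2.22] asked whether $F_{\mathcal U}(B(\ell^2))$ is trivial. Following [6], call $\mathcal U$ *flat* if there are nonincreasing $h_i:\omega\to[0,1]$ with $h_i(0)=1$, $\lim_jh_i(j)=0$, and
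$$\lim_{i\to\mathcal U}\|h_i-h_i\circ f\|_\infty=0\quad\text{for every strictly increasing }f:\omega\to\omega .$$
The previously known results are these.

- Farah, Phillips and Steprāns [6] proved that $F_{\mathcal U}(B(\ell^2))$ is trivial for selective ultrafilters, which exist under CH. It is nontrivial for flat ultrafilters, which exist in ZFC.
- Boedihardjo [2] proved that $F_{\mathcal U}(B(L^p))$, $1<p<\infty$, is trivial for selective ultrafilters and nontrivial for some ultrafilter.
- Chetcuti and Zamora-Avilés [3] proved that $F_{\mathcal U}(B(\ell^2))$ is nontrivial exactly when $\mathcal U$ is flat. Extending a result of Steprāns on P-points, they proved triviality for quasi P-points and for ultrafilters with the three functions property.

Both [6] and [3] ask whether ZFC alone provides an ultrafilter with trivial commutant. Non-flat ultrafilters need not be P-points, so the consistency of "there are no P-points" [14, 4] does not decide this. We show that the answer is no.

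Given $\mathcal U$ and $\varphi,\psi\in\omega^\omega$, write $\varphi\ll\psi$ if $\{i:f(\varphi(i))<\psi(i)\}\in\mathcal U$ for every $f\in\omega^\omega$. This relation orders the *skies* of the ultrapower $\omega^\omega/\mathcal U$ [12].

**Theorem 1.** *Every model of ZFC + CH has a forcing extension in which $\mathfrak c=\aleph_2$ and the following hold.*

1. *For every ultrafilter, if $\varphi\ll\psi$ then $\varphi\ll\chi\ll\psi$ for some $\chi$.*
2. *Every ultrafilter is flat.*
3. *$F_{\mathcal U}(B(\mathfrak X))$ is nontrivial for every ultrafilter $\mathcal U$ and every infinite-dimensional Banach space $\mathfrak X$ with a shrinking unconditional basis.*
4. *Every nonempty closed P-set in $\beta\omega\setminus\omega$ has cellularity $\mathfrak c$.*

Part 3 applies to $L^p$ with the Haar basis. Together with the CH results of [6, 2], it gives the following.

**Corollary 2.** *Let $1<p<\infty$, including the Hilbert space case $p=2$. If ZFC is consistent, then the existence of an ultrafilter $\mathcal U$ with $F_{\mathcal U}(B(L^p))$ trivial is independent of ZFC.*

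Part 4 strengthens the consistency of "there are no ccc closed P-sets" [7]. Hart and van Mill [8] ask whether ZFC provides a closed P-set of cellularity less than $\mathfrak c$. By part 4, it does not.

**Method.** Section 2 reduces Theorem 1 to a combinatorial principle, and Sections 3–7 force that principle. The main new tool is a tree forcing whose constraints can be satisfied using any one of many disjoint sets of coordinates. An arbitrary ultrafilter avoids half of these sets. So the generic can be controlled on a set in the ultrafilter without any P-point hypothesis.

Several ingredients are borrowed. The use of side-by-side perfect-set reals follows Dow [5]. The preparatory forcing is modelled on Jensen [9]. The "promises" are a form of halving from creature forcing [13, 10]. The iterated fusion follows Baumgartner and Laver [1]. Letting a reflected ultrafilter choose between two extensions comes from Chodounský and Guzmán [4].

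## 2. The combinatorial principle

"Almost all" means all but finitely many. A *gauge* is a nondecreasing unbounded function $\omega\to\omega$. For distinct binary sequences $x,y$ of equal length, $\Delta(x,y)$ is the first place where they differ. For $s\subseteq2^\omega$, put $s|n=\{x|n:x\in s\}$.

A *demand at $n$* is a partial function $\pi$ from the set $2^n$ of binary strings of length $n$ to $\{0,\dots,n\}$ such that
$$\max(\pi(z),\pi(z'))\ge\Delta(z,z')\qquad\text{for distinct }z,z'\in\operatorname{dom}\pi. \tag{2.1}$$
Let $X_n$ be the finite set of total demands at $n$, and let $X=\prod_nX_n$. Every demand extends to a total one by using the value $n$.

**Theorem 3.** *Every model of ZFC + CH has a forcing extension in which $\mathfrak c=\aleph_2$ and there are distinct $x_{\alpha,a}\in2^\omega$ $(\alpha<\omega_2,\ a<\omega)$ such that the following hold.*

**(A)** *Some family of $\aleph_1$ functions dominates $\omega^\omega$ pointwise.*

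**(B)** *If $\Lambda\subseteq\omega_2$ has size $\aleph_2$ and $f\in\omega^\omega$, there are distinct $\alpha,\beta\in\Lambda$ with $\Delta(x_{\alpha,a},x_{\beta,a})>f(a)$ for all $a$.*

**(C)** *For every ultrafilter $\mathcal W$ there are $e\in X$ and $\gamma<\omega_2$ with this property. For every $\alpha\ge\gamma$ and every gauge $g$ there is $E\in\mathcal W$ such that, for each $a$,*
$$e(n)(x_{\alpha,a}|n)\le g(n)\quad\text{for almost all }n\in E. \tag{2.2}$$

### Proof of Theorem 1 from Theorem 3

**Part 1.** Let $\varphi\ll\psi$ with respect to $\mathcal U$. Apply (C) to the nonprincipal ultrafilter $\mathcal W=\psi(\mathcal U)$. For $\alpha\ge\gamma$ put
$$\chi_\alpha(i)=e(\psi(i))\big(x_{\alpha,\varphi(i)}|\psi(i)\big).$$

Given an increasing $f$, choose a gauge $g$ with $f(g(n))<n$ for almost all $n$. Take $E$ as in (C), and let $h(a)$ bound the exceptions in (2.2). For $\mathcal U$-most $i$ we have $\psi(i)\in E$ and $\psi(i)>h(\varphi(i))$. Hence $f(\chi_\alpha(i))\le f(g(\psi(i)))<\psi(i)$ for $\mathcal U$-most $i$. Thus $\chi_\alpha\ll\psi$.

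Suppose that $\varphi\ll\chi_\alpha$ fails for all $\alpha\geq\gamma$. By (A), a single $f$ satisfies $\chi_\alpha\le f\circ\varphi$ modulo $\mathcal U$ for $\aleph_2$ many $\alpha$. Choose $\alpha,\beta$ among these as in (B), and let $h(a)=\Delta(x_{\alpha,a},x_{\beta,a})$. For $\mathcal U$-most $i$ we have $\psi(i)>h(\varphi(i))$. Then (2.1) gives
$$\max(\chi_\alpha(i),\chi_\beta(i))\ge h(\varphi(i))>f(\varphi(i)),$$
a contradiction.

**Part 2.** Starting from $0\ll\mathrm{id}$, use part 1 to choose $\varphi_t$ for dyadic $t\in[0,1]$ so that $\varphi_t\ll\varphi_s$ when $t<s$. Let $D_k=\{j2^{-k}:1\le j\le2^k\}$. Let $k(i)$ be the largest $k\le i$ for which $t\mapsto\varphi_t(i)$ is strictly increasing on $D_k$. Put
$$h_i(j)=2^{-k(i)}\,|\{t\in D_{k(i)}:\varphi_t(i)\ge j\}|.$$

Fix a strictly increasing $f$ and $l\in\omega$. For $\mathcal U$-most $i$, we have $k(i)\ge l$ and $f(\varphi_t(i))<\varphi_s(i)$ for all $t<s$ in $D_l$. For such $i$ and any $j$, the set $\{t\in D_{k(i)}:j\le\varphi_t(i)<f(j)\}$ is an interval containing at most one point of $D_l$. So $\|h_i-h_i\circ f\|_\infty\le2^{1-l}$.

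**Part 3.** This adapts [6, Theorem 4.1]. Renorm $\mathfrak X$ so that the norm of a diagonal operator is the supremum of the moduli of its entries. Let $M_i$ be diagonal with entries $h_i(j)$. Its distance from the scalars is at least $1/2$.

Fix $T\in B(\mathfrak X)$ and $\varepsilon>0$. Since the basis is shrinking, there are $0=j_0<j_1<\cdots$ such that
$$\sum_p\big(\|F_{p+2}TE_p\|+\|E_pTF_{p+2}\|\big)<\varepsilon .$$
Here $E_p$ and $F_p$ are the coordinate projections onto $[j_p,j_{p+1})$ and $[j_p,\infty)$. For $d=-1,0,1$ let $T_d=\sum_pE_{p+d}TE_p$, with $E_{-1}=0$. Averaging over signs gives $\|T_d\|\le\|T\|$. Also $\|T-T_{-1}-T_0-T_1\|<\varepsilon$.

By flatness, $\eta_i=\sup_p(h_i(j_p)-h_i(j_{p+1}))$ tends to $0$ along $\mathcal U$. The operator $M_i'=\sum_ph_i(j_p)E_p$ satisfies $\|M_i-M_i'\|\le\eta_i$ and $\|[M_i',T_d]\|\le\eta_i\|T\|$. Hence
$$\|[M_i,T]\|\le5\eta_i\|T\|+2\varepsilon .$$
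So $(M_i)$ is a nonscalar element of $F_{\mathcal U}(B(\mathfrak X))$.

**Part 4.** Let $K$ be a nonempty closed P-set. Then $\mathcal F=\bigcap K$ is a filter containing a pseudointersection of each of its countable subfamilies. Apply (C) to some $\mathcal W\in K$, and put $c_\alpha(n)=e(n)(x_{\alpha,0}|n)$ for $\alpha\ge\gamma$.

If $\{n:c_\alpha(n)>k\}\in\mathcal F$ for all $k$, then $c_\alpha$ tends to infinity on a member of $\mathcal W$. This contradicts (2.2) for a sufficiently slow gauge. So for some $k$, the set $A_\alpha=\{n:c_\alpha(n)\le k\}$ belongs to an ultrafilter in $K$.

For $\aleph_2$ many $\alpha$, both $k$ and $x_{\alpha,0}|(k+1)$ are the same. By (2.1) the corresponding sets $A_\alpha$ are almost disjoint. They define $\aleph_2$ disjoint nonempty open subsets of $K$. ∎

## 3. Preparing the ground model

A *stack* of length $\eta$ is a family $(S^\xi_j)_{\xi<\eta,\,j<\omega}$ of nonempty perfect subsets of $2^\omega$, pairwise disjoint for each fixed $\xi$, that satisfies (J1) and (J2) below. A *piece of level $\xi$* is a nonempty relatively clopen subset of some $S^\xi_j$. Write $S^\xi_{\le k}=\bigcup_{j\le k}S^\xi_j$. For $\xi<\zeta<\eta$ we require:

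**(J1)** Each $S^\zeta_j$ is contained in some $S^\xi_{\le k}$.

**(J2)** Each piece of level $\xi$ contains some $S^\zeta_j$.

Given a stack of length $\omega_1$, let $J$ be the set of pieces, ordered by inclusion. Let $R$ be the countable support product consisting of all countable partial functions $\omega_2\times\omega\to J$. For $u\in R$ and finite $A\subseteq\operatorname{dom}u$, put $u[A]=\bigcup_{\iota\in A}u(\iota)$.

Partition $\omega$ into consecutive intervals $B_l$ with $|B_l|=2^{l^2}$. A condition $r\in R$ *fuses* a sequence $(u_i)$ in $R$ if $\{u_i:i\in B_l\}$ is predense below $r$ for every $l$.

For $r\in R$, the game $\Gamma(r)$ has $\omega$ moves. At move $i$, player I plays any $v_i\in R$ and a finite $A_i\subseteq\operatorname{dom}v_i$. Player II answers with $u_i\le v_i$. Player I wins if both of the following hold:

- some $r'\le r$ fuses $(u_i)$;
- there is $\delta<\omega_1$ such that each $S^\delta_j$ is contained in $u_i[A_i]$ for almost all $i$.

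For a gauge $g$ and $s\subseteq2^\omega$, let
$$\operatorname{Bad}_g(s)=\{n:\ g(n)<\Delta(x,y)<n\text{ for some distinct }x,y\in s\}.$$

**Lemma 4.** *Under CH, a $\sigma$-closed forcing of size $\aleph_1$ adds a stack of length $\omega_1$ such that:*

**(J3)** *For no $r$ does II have a winning strategy in $\Gamma(r)$.*

**(J4)** *For every gauge $g$ there are arbitrarily large $\delta<\omega_1$ for which the sets $\operatorname{Bad}_g(S^\delta_j)$, $j<\omega$, are pairwise disjoint.*

*Proof.* Force with stacks of nonzero countable length, ordered by end extension. Fix such a stack, a gauge $g$, and a countable partial function $r$ from $\omega_2\times\omega$ to its pieces.

We construct a play. Player II either always answers $u_i=v_i$, or follows a given name for a strategy. In the second case, at each move we extend the stack so that it decides II's answer and includes all pieces in that answer. Let $\delta$ be the length of the union of all these stacks.

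At any time, countably many coordinates are in use. Each carries one piece, except for finitely many *active* coordinates. We start from $r$. At the beginning of round $l$, the active coordinates are $\iota_0,\dots,\iota_{l-1}$. The coordinate $\iota_j$ carries $2^{l-j}$ pieces, and all active pieces are pairwise disjoint. Round $l$ has three parts.

(i) There are at most $2^{l^2}$ ways to select one piece at each active coordinate. Treat them in turn during the moves $i\in B_l$, repeating if necessary. For a given selection, copy each unselected active piece to a new inactive coordinate. Let $v_i$ consist of the selected pieces and the pieces at all inactive coordinates. Let $A_i$ consist of the active coordinates and the new ones. After II answers, replace each piece by its value in $u_i$, shrinking each unselected piece along with its copy. All coordinates of $u_i$ remain in use.

(ii) Put a piece $t_l$ at a new coordinate, and activate an inactive coordinate $\iota_l$. Shrink the active pieces so that they are pairwise disjoint and have level at least $\xi_l$.

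(iii) Split each active piece $t$ in turn into two nonempty pieces $t\cap[w0]$ and $t\cap[w1]$, where brackets denote cylinder sets. Choose $w$ longer than all earlier choices, and so long that the finite set $\{n:g(n)<|w|<n\}$ misses all earlier such sets.

Choose $\iota_l,t_l,\xi_l$ by bookkeeping, so that:

- every coordinate in use is eventually activated;
- every piece of level below $\delta$ is some $t_l$;
- every $\xi<\delta$ equals $\xi_l$ for infinitely many $l$.

Let $S^\delta_j$ be the intersection, over the rounds after its activation, of the unions of the pieces at $\iota_j$. These sets are perfect and pairwise disjoint. By (ii), they extend the stack by one level. By (iii), their sets $\operatorname{Bad}_g$ are pairwise disjoint. The case of trivial answers therefore shows that the generic stack has length $\omega_1$ and satisfies (J4).

Put $r'(\iota_j)=S^\delta_j$, so that $r'\le r$. Let $v\le r'$ and fix $l$. For $j<l$, the piece $v(\iota_j)$ is covered by the finitely many disjoint compact pieces at $\iota_j$ after part (i) of round $l$. It meets one of them in a nonempty relatively clopen set. Hence $v$ is compatible with the $u_i$, $i\in B_l$, for the resulting selection. So $r'$ fuses $(u_i)$.

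Finally, $u_i[A_i]$ is the union of the active pieces after move $i$. It contains $S^\delta_j$ once $\iota_j$ is active. Thus the extended stack forces that I wins this play, which proves (J3). ∎

From now on, $V$ is a model of CH with a stack satisfying (J1)–(J4). **The stack, $J$ and $R$ are always those of $V$**, even when we work in an extension.

## 4. The forcing $Q$

The following definitions are made in an arbitrary forcing extension $W$ of $V$.

### Menus

A *menu* is a sequence $H=(H_n)$, where $H_n$ is a set of demands at $n$ containing the empty demand. Inclusion and intersection of menus are coordinatewise, and $\subseteq^*$ means inclusion for almost all $n$.

Let $H(s,k)_n$ consist of all demands at $n$ with domain contained in $s|n$ and values at most $k$. A menu $H$ is *admissible at $\xi$* if $H(S^\xi_{\le k},k)\subseteq^*H$ for every $k$. It is *admissible* if this holds for some $\xi<\omega_1^V$. By (J1), admissibility at $\xi$ implies
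$$H(s,k)\subseteq^*H\quad\text{for all }k\text{ and all finite unions }s\text{ of pieces of level}\ge\xi. \tag{4.1}$$
In particular, finite intersections of admissible menus are admissible.

### Frames

Put $\nu(m)=2^{m^2}\prod_{n<m}|X_n|$ and $N(m)=2^{\nu(m)}$. A *block* consists of:

- an interval $[m,m')$ of integers;
- a nonempty family $\mathcal Y$ of pairwise disjoint nonempty subsets of this interval, called *colours*;
- a rational $d\ge0$, called the *promise* at $m$.

The block has *norm at least $k$* if
$$\log_2|\mathcal Y|\ge d+N(m)^k.$$

A *frame* is an infinite sequence of blocks on consecutive intervals such that, for each $k$, almost all blocks have norm at least $k$. It need not start at $0$. The endpoints of its intervals are its *cut points*. A block of norm at least $1$ starting at $m$ has at least $2m$ colours, hence at least twice as many as any earlier block.

A frame $\Sigma'$ *coarsens* $\Sigma$ if two things hold. Its cut points are cut points of $\Sigma$, and each colour of each $\Sigma'$-block contains a colour of every $\Sigma$-block inside that block. Write $\Sigma'\le\Sigma$ if, in addition, the promise of $\Sigma'$ is at least that of $\Sigma$ at every cut point of $\Sigma'$. Write $\Sigma'\le^*\Sigma$ if this last requirement holds at almost all cut points.

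Consecutive blocks with at least $\rho$ colours each can be *glued* into one block with $\rho$ colours, by taking the union of their $j$-th colours for each $j\le\rho$.

### Conditions

The *nodes* of a closed set $T\subseteq X$ are the finite initial segments of its members. Let $T_\sigma$ be the set of members extending $\sigma$. A node $\tau$ *meets* a demand $\pi$ at $n$ if $\tau(n)\supseteq\pi$.

Call $T$ *$(\Sigma,H)$-thick* if the following holds for each block $[m,m')$ of $\Sigma$ and each of its colours $Y$:

> For every node $\sigma$ of length $m$ and all demands $\pi_n\in H_n$ $(n\in[m,m')\setminus Y)$, some node of length $m'$ extends $\sigma$ and meets all these demands.

Thickness survives coarsening $\Sigma$ and shrinking $H$.

A condition in $Q$ is a triple $q=(T,\Sigma,H)$. Here $\Sigma$ is a frame, $H$ is an admissible menu, and $T$ is a $(\Sigma,H)$-thick closed set with exactly one node whose length is the first cut point. This node is the *stem*. The order is
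$$(T',\Sigma',H')\le(T,\Sigma,H)\iff T'\subseteq T\ \text{ and }\ \Sigma'\le^*\Sigma .$$

If $\sigma$ is a node whose length is a cut point, let $q|\sigma$ consist of $T_\sigma$, the tail of $\Sigma$ from $|\sigma|$, and $H$. For each fixed cut point, these conditions form a finite predense set below $q$. The stems in a generic filter determine a point $e\in X$, which lies in $T$ for every condition in the filter.

### Fusion

Write $q'\le_{k,s}q$ if
$$T'\subseteq T,\qquad \Sigma'\le\Sigma,\qquad H\cap H(s,k)\subseteq H'\subseteq H,$$
and there is a common cut point $m\ge k$ such that:

- $q$ and $q'$ have the same cut points, blocks and nodes up to $m$;
- all blocks of $q'$ from $m$ on have norm at least $k$.

This relation persists when $s$ is made smaller.

**Lemma 5.** *Let $q_i=(T^i,\Sigma^i,H^i)$, $i\ge i_0$, satisfy $q_{i+1}\le_{i,s_i}q_i$ and $H(s_i,i)\subseteq^*H^i$. Suppose that, for some $\delta$, each $S^\delta_j$ is contained in almost all $s_i$. Then*
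$$\lim_iq_i=\Big(\bigcap_iT^i,\ \lim_i\Sigma^i,\ \bigcap_iH^i\Big)$$
*is a condition below every $q_i$.*

*Proof.* Let $m^i\ge i$ witness $q_{i+1}\le_{i,s_i}q_i$, and put $\mu_i=\min_{j\ge i}m^j$. All $q_j$ with $j\ge i$ have $\mu_i$ as a cut point, and they have the same blocks and nodes up to $\mu_i$. So the frames converge. By compactness, $\bigcap_jT^j$ has these same nodes up to $\mu_i$.

Each block of the limit is a block of $\Sigma^i$ or has norm at least $i$. Hence the limit is a frame, and it is $\le\Sigma^i$. Thickness is inherited block by block.

Given $k$, choose $i\ge k$ with $S^\delta_{\le k}\subseteq s_j$ for all $j\ge i$. Then $H(S^\delta_{\le k},k)_n\subseteq H^i_n$ for almost all $n$. Each such inclusion passes to every later $H^j$. So $\bigcap_jH^j$ is admissible at $\delta$. ∎

## 5. The decision lemma

In this section we assume that $W$ satisfies the following statement. Section 6 verifies it in the models we use.

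**(S)** Let $r\in R$, and let a dense open set $E(\bar u)\subseteq R$ be assigned to each finite sequence $\bar u$ from $R$. Then some sequence with $u_i\in E(u_0,\dots,u_{i-1})$ for all $i$ is fused by some $r'\le r$.

Taking dense sets that decide the $l$-th value of a name when $i\in B_l$, we see that $R$ has the *Sacks property* over $W$. That is, for every $f:\omega\to W$ in an $R$-extension of $W$, there is $\phi\in W$ with $f(l)\in\phi(l)$ and $|\phi(l)|\le2^{l^2}$ for all $l$.

**Lemma 6.** *Assume (S). Let $D\subseteq Q\times R$ be open and dense below $(q,u)$. Let $A\subseteq\operatorname{dom}u$ be finite and let $k\in\omega$. Then there are $u'\le u$, a condition $q'\le_{k,u'[A]}q$, and a finite $C\subseteq Q$ predense below $q'$, such that $C\times\{u'\}\subseteq D$.*

*Proof.* Write $q=(T,\Sigma,H)$. We may add to $D$ all pairs incompatible with $(q,u)$, because the pairs we obtain will lie below $(q,u)$. So assume that $D$ is dense.

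### Step 1: a common frame

We build a frame $\Sigma^\infty$ with cut points $k\le n_0<n_1<\cdots$, producing one block in each round. Let $T_l$ be the set of nodes of $T$ of length $n_l$, and let $\nu_l=\nu(n_l)$. Note that $2^{l^2}|T_l|\le\nu_l$.

Round $l$ begins with a frame $\Theta\le\Sigma$ starting at $n_l$, all of whose blocks have norm at least $k+l+1$. For $l=0$ take a tail of $\Sigma$. Let $\lambda^-$ be the first promise of $\Theta$, and let
$$\lambda^+=\lambda^-+N(n_l)^{k+l+1}.$$
During the round we update $\Theta,\lambda^-,\lambda^+$. Every block of $\Theta$ will always have at least $2^{\lambda^+}$ colours.

The round has one move for each $i\in B_l$. A move starts from some $v\in R$ with $A\subseteq\operatorname{dom}v$ and runs through all $\sigma\in T_l$. For each $\sigma$, put $\lambda=(\lambda^-+\lambda^+)/2$ and ask:

> Is there $(q^*,v^*)\in D$ below $((T_\sigma,\Theta,H),v)$ such that $q^*$ has stem $\sigma$, every block of $q^*$ has at least $2^\lambda$ colours, and its menu satisfies $H(v^*[A],k)_n\subseteq H^*_n$ for all $n\ge n_l$?

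If not, set $\lambda^-:=\lambda$. If so, record such a $q^*$ as $q_{i,\sigma}$, and set $v:=v^*$ and $\lambda^+:=\lambda$. In that case also replace $\Theta$ by the frame of $q^*$, raising finitely many promises so that it is $\le$ the old $\Theta$.

At most $\nu_l$ questions are asked, and each halves $\lambda^+-\lambda^-$. So at the end of the round, $\lambda^+-\lambda^-\ge N(n_l)^{k+l}$.

Choose a cut point $n_{l+1}>n_l$ of $\Theta$ from which on all norms are at least $k+l+2$. Glue the blocks in $I_l=[n_l,n_{l+1})$ into one block with at least $2^{\lambda^+}$ colours, and give it the promise $\lambda^-$. This is block $l$ of $\Sigma^\infty$, and it has norm at least $k+l$. The remaining tail of $\Theta$ starts the next round.

We use (S) to choose the conditions $v$. At move $i$, the conditions lying below the final $v$ of some possible run of that move form a dense open set. Given $u_i$ in this set, choose such a run by a fixed well-ordering and continue from it. By (S), we obtain in $W$ a complete construction and $r\le u$ fusing $(u_i)$.

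The construction has the following properties.

- $\Sigma^\infty\le\Sigma$.
- The tail of $\Sigma^\infty$ from $n_l$ is $\le^*$ every frame that occurred in round $l$, including those of the recorded conditions.
- If $q_{i,\sigma}$ was recorded, then $(q_{i,\sigma},u_i)\in D$, and its menu includes $H(u_i[A],k)_n$ for all $n\ge|\sigma|$.

Let $K\ni r$ be $R$-generic over $W$. We argue in $W[K]$. This is harmless, since the objects we finally obtain will lie in $W$ and their required properties are absolute. Put
$$O=\{\sigma:\ q_{i,\sigma}\text{ was recorded for some }i\text{ with }u_i\in K\}.$$

**Claim 1.** *If $q''=(T'',\Sigma'',H'')\in Q^W$, $T''\subseteq T$ and $\Sigma''\le^*\Sigma^\infty$, then $T''$ has arbitrarily long nodes in $O$.*

By genericity, (J2) and (4.1), there is $(q^*,v^*)\in D$ with $q^*\le q''$, $v^*\in K$ and $H(v^*[A],k)\subseteq^*H^*$. Take any cut point $n_l$ of $q^*$ so large that:

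- this inclusion holds from $n_l$ on;
- all blocks of $q^*$ from $n_l$ on have norm at least $1$;
- the promise of $q^*$ at $n_l$ is at least the promise $d$ of $\Sigma^\infty$ there.

Then every block of $q^*$ from $n_l$ on has at least $2^d$ colours.

Take a node $\sigma$ of $q^*$ of length $n_l$, and take $i\in B_l$ with $u_i\in K$. Suppose the question for $(i,\sigma)$ was answered negatively. Its threshold $\lambda$ was then at most $d$, the final value of $\lambda^-$. But $q^*|\sigma$, together with a common extension of $v^*$ and $u_i$, witnesses a positive answer for any such threshold. This contradiction shows that $\sigma\in O$, and proves Claim 1.

### Step 2: reaching $O$ while meeting demands

Let $\rho$ be the number of colours of block $0$ of $\Sigma^\infty$. For $l\ge1$, let $\mathcal Y_l$ be the set of colours of block $l$. Form $\kappa_l=\lfloor|\mathcal Y_l|/\rho\rfloor\ge2$ disjoint *groups* of $\rho$ colours each. We identify a group with its union. These choices are made in $W$.

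Let $\tau\in T_l$ and $U\subseteq T_{l+1}$. A group $M$ *steers $\tau$ into $U$* if there are demands $\pi_n\in H_n$ $(n\in M)$ such that every extension of $\tau$ in $T_{l+1}$ meeting them belongs to $U$. Call $U$ *easy at $\tau$* if at least $\kappa_l/\nu_l$ groups steer $\tau$ into $U$. An easy set is nonempty by thickness, since some colour lies outside any given group.

For $1\le l\le L$, define by downward recursion
$$Z^L_L=T_L\setminus O,\qquad Z^L_l=\{\tau\in T_l\setminus O:\ Z^L_{l+1}\text{ is easy at }\tau\}\quad(l<L).$$
For fixed $l$, these finite sets decrease with $L$, so they stabilize at a set $Z_l$. The set $Z_{l+1}$ is easy at every $\tau\in Z_l$.

**Claim 2.** *Every $Z_l$ is empty.*

Otherwise $Z_l\ne\emptyset$ for all large $l$. By the Sacks property, there is in $W$ a sequence of families $\mathcal Z_l\subseteq\mathcal P(T_{l+1})$ with $Z_{l+1}\in\mathcal Z_l$ and $|\mathcal Z_l|\le2^{l^2}$.

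Work in $W$. There are at most $\nu_l$ pairs $(\tau,U)\in T_l\times\mathcal Z_l$ with $U$ easy at $\tau$. Form a *new colour* by taking one steering group for each such pair, together with one spare group. Repeat this, never using a group twice. A choice is available as long as fewer than $\kappa_l/\nu_l$ groups have been used. So we obtain
$$\left\lfloor\frac{\kappa_l}{\nu_l(\nu_l+1)}\right\rfloor$$
disjoint new colours.

For large $l$, the base-2 logarithm of this number is at least $\log_2|\mathcal Y_l|-N(n_l)$. Keeping the promise, we get a block of norm at least $k+l-1$. Thus from some $l_*$ on, the new blocks form a frame $\Sigma''\le\Sigma^\infty$. We may assume $Z_{l_*}\ne\emptyset$.

Fix $\sigma\in Z_{l_*}$. Let $T''$ consist of those $e\in T_\sigma$ such that, for all $l\ge l_*$,
$$e|n_{l+1}\in U\quad\text{whenever }U\in\mathcal Z_l\text{ is easy at }e|n_l .$$
This closed set is coded in $W$.

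It is nonempty and $(\Sigma'',H)$-thick. Indeed, suppose we are given a node $\tau$, a new colour $Y$, and demands off $Y$. Add the steering demands on the groups of $Y$ that belong to pairs $(\tau,U)$. Then apply the thickness of $T$ with a colour from the spare group. The resulting node satisfies the displayed requirement. Repeating this in all later blocks extends it to a member of $T''$.

By induction, every node of $T''$ of length $n_l$, $l\ge l_*$, lies in $Z_l$, and hence outside $O$. This contradicts Claim 1, so Claim 2 holds.

We deduce the following.

> **(†)** For each $l'\ge1$ there are $L>l'$ and groups $M_l$ $(l'\le l<L)$ with this property. Given a node in $T_{l'}$ and demands from $H$ on $\bigcup_lM_l$, the node extends to a member of $O$ of length at most $n_L$ that meets all the demands below its length.

To see this, choose $L>l'$ with $Z^L_{l'}=\emptyset$. Each $\tau\in T_l\setminus(O\cup Z^L_l)$ is steered into $Z^L_{l+1}$ by fewer than $\kappa_l/\nu_l$ groups. Since $|T_l|\le\nu_l$, some group $M_l$ steers none of these nodes into $Z^L_{l+1}$. Until we reach $O$, we can therefore meet the demands on $M_l$ while staying outside $Z^L_{l+1}$. As $Z^L_L=T_L\setminus O$, we reach $O$ by level $L$.

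### Step 3: the condition $q'$

Apply (†) successively to obtain $1=l_0<l_1<\dots<l_\rho$, with groups $M_l$ witnessing (†) on each segment $[l_{j-1},l_j)$. For $1\le j\le\rho$, let $Y_j$ be the union of:

- the $j$-th colour of block $0$;
- the sets $I_l\setminus M_l$ for $l\in[l_{j-1},l_j)$;
- the $j$-th colour of $M_l$ for all other $l\in[1,l_\rho)$.

The sets $Y_j$ are pairwise disjoint. Each contains a colour of every block $l<l_\rho$ of $\Sigma^\infty$. With the promise of block $0$, they define a block on $[n_0,n_{l_\rho})$ of norm at least $k$. Let $\Sigma'$ consist of the blocks of $\Sigma$ below $n_0$, this new block, and the tail of $\Sigma^\infty$ from $n_{l_\rho}$.

Let $O^*$ be the set of minimal nodes of $O\cap\bigcup_{1\le l\le l_\rho}T_l$. For each $\sigma\in O^*$, choose a recorded condition $q_{i,\sigma}=(T^\sigma,\Sigma^\sigma,H^\sigma)$ with $u_i\in K$. Let $C$ be the finite set of these conditions. Choose $u'\in K$ below $r$ and all these $u_i$. Then $C\times\{u'\}\subseteq D$. Put
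$$T'=\bigcup_{\sigma\in O^*}T^\sigma,\qquad H'_n=H_n\cap\bigcap\{H^\sigma_n:\sigma\in O^*,\ |\sigma|\le n\}.$$
Only finitely many choices were made, so $q'=(T',\Sigma',H')$ and $C$ belong to $W$. The menu $H'$ is admissible and includes $H\cap H(u'[A],k)$.

We check thickness in the new block. Take a node in $T_0$, a colour $Y_j$, and demands from $H'$ off $Y_j$. Extend the node inside $T$, one $\Sigma^\infty$-block at a time and meeting the demands, until it first enters $O^*$. In the $j$-th segment the demands lie only on the groups $M_l$. So by (†), we can arrange that this happens by level $l_j$, at some $\sigma\in O^*$.

Now continue inside $T^\sigma$. This is possible because the tail of $\Sigma^\infty$ coarsens $\Sigma^\sigma$ and $Y_j$ contains a colour of each remaining block.

The same argument shows that $T'$ and $T$ have the same nodes of length $n_0$. Thickness in earlier blocks is therefore inherited from $T$, and in later blocks from the $T^\sigma$. Hence $q'\in Q$ and $q'\le_{k,u'[A]}q$.

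Finally, each node $\tau$ of $T'$ of length $n_{l_\rho}$ extends exactly one $\sigma\in O^*$, and $q'|\tau$ lies below the corresponding member of $C$. So $C$ is predense below $q'$. ∎

## 6. The iteration

In $V$, let $(P_\gamma)_{\gamma\le\omega_2}$ be the countable support iteration whose $\beta$-th iterand is $Q$ as computed in $V^{P_\beta}$. Conditions are countable partial functions.

For finite $F\subseteq\operatorname{dom}p$, write $p'\le_{F,k,s}p$ if $p'\le p$ and $p'|\beta\Vdash p'(\beta)\le_{k,s}p(\beta)$ for all $\beta\in F$. Consider the following statement.

**$(*)_\gamma$** Let $D\subseteq P_\gamma\times R$ be open and dense below $(p,u)$. Let $F\subseteq\operatorname{dom}p$ and $A\subseteq\operatorname{dom}u$ be finite, and let $k\in\omega$. Then there are $u'\le u$, $p'\le_{F,k,u'[A]}p$, and a finite $C\subseteq P_\gamma$ predense below $p'$, such that $C\times\{u'\}\subseteq D$.

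**Lemma 7.** *Assume $(*)_\gamma$, and let $(p,r)\in P_\gamma\times R$. Suppose a rule assigns a dense open set $D_i\subseteq P_\gamma\times R$ to each finite history $(p_0,u_0,\dots,u_{i-1},p_i)$. Then there are an infinite history with $p=p_0\ge p_1\ge\cdots$, a lower bound $p'$ of the $p_i$, and $r'\le r$, such that:*

1. *$r'$ fuses $(u_i)$;*
2. *for each $i$, some finite $C_i$ predense below $p'$ satisfies $C_i\times\{u_i\}\subseteq D_i$;*
3. *$\operatorname{dom}p'=\bigcup_i\operatorname{dom}p_i$, and $p'|\beta\Vdash p'(\beta)=\lim_ip_i(\beta)$ for each $\beta\in\operatorname{dom}p'$.*

*Proof.* We define a strategy for II in $\Gamma(r)$. Along the way, choose increasing finite sets $F_i\subseteq\operatorname{dom}p_i$ that exhaust $\bigcup_i\operatorname{dom}p_i$.

Suppose I plays $(v_i,A_i)$. Consider the pairs $(b,v)\in D_i$ below $(p_i,v_i)$ such that $b$ forces
$$H(v[A_i],i)\subseteq^*\text{the menu of }p_i(\beta)\qquad\text{for all }\beta\in F_i .$$
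This set is open. It is dense below $(p_i,v_i)$: first decide levels at which these finitely many menus are admissible, then use (J2) and (4.1).

Applying $(*)_\gamma$ to this set gives $u_i\le v_i$, a condition $p_{i+1}\le_{F_i,i,u_i[A_i]}p_i$, and a finite set $C_i$. Player II answers $u_i$. For $\beta\in F_i$, the condition $p_{i+1}|\beta$ forces the displayed inclusion with $v=u_i$.

By (J3), I wins some play against this strategy. This gives $r'$ and $\delta$. Now define $p'$ by recursion on $\beta$. The condition $p'|\beta$ lies below every $p_i|\beta$. So it forces that a tail of $(p_i(\beta))_i$ satisfies the hypotheses of Lemma 5 with $s_i=u_i[A_i]$. Let $p'(\beta)$ name the limit. ∎

**Lemma 8.** *Assume $(*)_\gamma$.*

*(a) $P_\gamma$ forces (S).*

*(b) For every $f:\omega\to V$ in the extension by $P_\gamma\times R$, there is in $V$ a sequence of finite sets $\phi(l)$ with $f(l)\in\phi(l)$ for all $l$.*

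*Proof.* For (a), let $\dot E$ name an assignment as in (S). Apply Lemma 7 with
$$D_i=\{(b,v):b\Vdash v\in\dot E(u_0,\dots,u_{i-1})\}.$$
Then $p'$ forces $u_i\in\dot E(u_0,\dots,u_{i-1})$ for all $i$. The statement that $r'$ fuses $(u_i)$ is absolute.

For (b), let $D_i$ consist of the pairs deciding $\dot f(l)$, where $i\in B_l$. Then $\bigcup_{i\in B_l}C_i\times\{u_i\}$ is finite and predense below $(p',r')$. ∎

**Lemma 9.** *$(*)_\gamma$ holds for every $\gamma\le\omega_2$.*

*Proof.* We use induction on $\gamma$. The case $\gamma=0$ is trivial. We may assume that all members of $D$ lie below $(p,u)$.

*Case 1: $F\subseteq\beta$ for some $\beta<\gamma$.* The set $\{(p^*|\beta,v):(p^*,v)\in D\}$ is open and dense below $(p|\beta,u)$. By $(*)_\beta$, we obtain $u'$, a condition $p''\le_{F,k,u'[A]}p|\beta$, and finitely many $(p^j,u')\in D$ whose restrictions $p^j|\beta$ are predense below $p''$.

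Let $p'|\beta=p''$. From $\beta$ on, let $p'$ follow $p^j$, where $j$ is least such that $p^j|\beta$ is in the generic filter. Fill any missing coordinates arbitrarily. Then $p'$, $u'$ and $C=\{p^j\}_j$ are as required.

*Case 2: $\gamma=\beta+1$ and $\beta\in F$.* By Lemma 8(a), Lemma 6 applies in $V^{P_\beta}$ to the subset of $Q\times R$ induced by $D$. Consider the pairs $(b,v)\le(p|\beta,u)$ for which there are names $\dot q',\dot q_1,\dots,\dot q_t$ such that:

- $b$ forces that $\dot q'\le_{k,v[A]}p(\beta)$ and that $\{\dot q_1,\dots,\dot q_t\}$ is predense below $\dot q'$;
- $(b^\frown\dot q_h,v)\in D$ for all $h\le t$.

These pairs form an open set, and by Lemma 6 it is dense below $(p|\beta,u)$.

Apply $(*)_\beta$ to this set with $F\cap\beta$. We obtain $u'$, $p''$ and finitely many conditions $b_j$ predense below $p''$. Let $p'|\beta=p''$, and let $p'(\beta)$ be the name $\dot q'$ attached to the first $b_j$ in the generic filter. The finitely many associated conditions $b_j{}^\frown\dot q_h$ form $C$. ∎

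**Lemma 10.** *For $\gamma<\omega_2$, $P_\gamma$ has a dense subset $P'_\gamma$ of size at most $\aleph_1$. The forcing $P_{\omega_2}\times R$ is $\aleph_2$-cc.*

*Proof.* We use induction on $\gamma$, and code conditions of $Q$ by subsets of $\omega$. A *countable $P_\beta$-name* is a countable set of pairs $(\check n,b)$ with $b\in P'_\beta$. By CH there are at most $\aleph_1$ such names for each $\beta<\gamma$.

Given $p\in P_\gamma$, apply Lemma 7 with the following bookkeeping. For all $i,n$ and $\beta\in\operatorname{dom}p_i$, some later $D_j$ consists of the pairs $(b,v)$ such that $b|\beta$ extends a member of $P'_\beta$ deciding the $n$-th bit of $p_i(\beta)$. Then $p'|\beta$ forces $p_i(\beta)$ to equal a countable name $\tau_{i,\beta}$.

By Lemma 7(3) and induction on coordinates, the countable array $(\tau_{i,\beta})$ determines $p'$ up to equivalence. There are at most $\aleph_1$ such arrays. This gives $P'_\gamma$.

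Now take $\aleph_2$ conditions in $P_{\omega_2}\times R$. By CH, we may assume that their domains form $\Delta$-systems and that their $R$-parts agree on the root. The root for $P_{\omega_2}$ lies below some $\gamma<\omega_2$. Two of the restrictions to $\gamma$ are compatible, and then so are the two conditions. ∎

## 7. Proof of Theorem 3

Let $G\times K$ be $P_{\omega_2}\times R$-generic over $V$. By Lemmas 8–10, cardinals are preserved and every function in $\omega^\omega$ is dominated by one from $V$. This gives **(A)**. It also shows that every gauge lies above a gauge from $V$.

Let $x_{\alpha,a}$ be the real determined by $K$ at coordinate $(\alpha,a)$. These reals are distinct because pieces are perfect. The forcing has a dense subset of size $\aleph_2$, and by Lemma 8(b) every real has a name using countably many of its members. Hence $\mathfrak c=\aleph_2$.

### Proof of (B)

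We may assume $f\in V$. Let $(p,u)$ force that $\dot\Lambda$ has size $\aleph_2$. For $\aleph_2$ many $\alpha$, choose $(p_\alpha,u_\alpha)\le(p,u)$ forcing $\alpha\in\dot\Lambda$, with $\{\alpha\}\times\omega\subseteq\operatorname{dom}u_\alpha$.

By CH, we may assume that the $u_\alpha$ agree on their common domains and that $u_\alpha(\alpha,a)=t_a$ does not depend on $\alpha$. Choose $\alpha\ne\beta$ with $p_\alpha,p_\beta$ compatible.

For each $a$, choose $w_a\in t_a|(f(a)+1)$. In $u_\alpha\cup u_\beta$, shrink both coordinates $(\alpha,a)$ and $(\beta,a)$ to $t_a\cap[w_a]$. Together with a common extension of $p_\alpha$ and $p_\beta$, this forces the conclusion of (B).

### Proof of (C)

Let $\dot{\mathcal W}$ name the ultrafilter. Let $R_\gamma$ be the part of $R$ on $\gamma\times\omega$, and write $G_\gamma,K_\gamma$ for the restricted generics.

By Lemma 8(b), for $\gamma<\omega_2$ every subset of $\omega$ in $V[G_\gamma]$ has a countable $P_\gamma$-name. If $\operatorname{cf}\gamma=\omega_1$, it therefore lies in some $V[G_\beta]$ with $\beta<\gamma$.

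For each $\beta<\omega_2$ and each countable $P_\beta$-name $\dot E$, fix a maximal antichain deciding whether $\dot E\in\dot{\mathcal W}$. By Lemma 10, there is $\gamma<\omega_2$ of cofinality $\omega_1$ such that all these antichains for $\beta<\gamma$ lie in $P_\gamma\times R_\gamma$. Then
$$\mathcal W\cap V[G_\gamma]\in V[G_\gamma][K_\gamma].$$

Let $e$ be the point of $X$ added at stage $\gamma$. Fix $\alpha\ge\gamma$ and a gauge $g$, which we may take in $V$. The $\gamma$-th coordinate of $G$ and the part of $K$ on $\{\alpha\}\times\omega$ are generic for $Q^{V[G_\gamma]}\times(J^\omega)^V$ over $V[G_\gamma][K_\gamma]$. So it suffices to prove the following density statement in that model:

> Every $(q,(t_a)_a)$ has an extension that forces (2.2) for all $a$, for some $E\in\mathcal W\cap V[G_\gamma]$.

Write $q=(T,\Sigma,H)$, with $H$ admissible at $\xi$. By extending the stem, assume that every block has at least two colours. By decreasing $g$ within $V$, assume that $g(n)\le n$ and
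$$H(S^\xi_{\le g(n)},g(n))_n\subseteq H_n\quad\text{for almost all }n. \tag{7.1}$$

*Choosing the pieces.* Take $\delta$ as in (J4) for $g$, above $\xi$ and above the levels of all $t_a$. By (J2), each $t_a$ contains infinitely many of the sets $S^\delta_j$. In $V$, choose pairwise distinct indices $j_0(a),j_1(a)$ $(a<\omega)$ with $S^\delta_{j_\epsilon(a)}\subseteq t_a$.

The two sets $\bigcup_a\operatorname{Bad}_g(S^\delta_{j_\epsilon(a)})$, $\epsilon=0,1$, are disjoint. Fix $\epsilon$ for which this set, call it $B$, is not in $\mathcal W$. Put $j(a)=j_\epsilon(a)$ and $t'_a=S^\delta_{j(a)}$.

*Choosing the colours.* Divide the colours of each block of $\Sigma$ into two classes, each containing at least a third of them. Keeping all the first classes, or all the second classes, gives a frame $\le\Sigma$. For one of these two frames, $\Sigma'$, the union $U$ of all its colours is not in $\mathcal W$.

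*Choosing $E$.* By (J1) and compactness, there is a gauge $k\le g$ such that for almost all $n$,
$$S^\delta_{\le k(n)}\subseteq S^\xi_{\le g(n)},\qquad \Delta(x,y)\le g(n)\ \text{ for }x\in S^\delta_j,\ y\in S^\delta_{j'},\ j<j'\le k(n). \tag{7.2}$$
Let $E$ consist of those $n\notin B\cup U$ beyond the stem for which (7.1) and (7.2) hold. Then $E\in\mathcal W\cap V[G_\gamma]$.

*Defining the extension.* For $n\in E$, put
$$L_n=\bigcup\{t'_a|n:\ j(a)\le k(n)\},\qquad H'_n=H(S^\delta_{\le k(n)},k(n))_n .$$
For $n\notin E$, put $H'_n=H_n$. The menu $H'$ is admissible at $\delta$. Let
$$T'=\{e'\in T:\ e'(n)(z)\le g(n)\text{ for all }n\in E\text{ and }z\in L_n\}.$$

Let $n\in E$, $z\in L_n$, and $z'\in S^\delta_{\le k(n)}|n$ with $z'\neq z$. Then $\Delta(z,z')\le g(n)$. If they come from different sets $S^\delta_j$, this follows from (7.2). If they come from the same set, it follows from $n\notin B$.

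Consequently, each $\pi\in H'_n$ extends to a demand $\pi^+$ by assigning the value $g(n)$ to all of $L_n\setminus\operatorname{dom}\pi$. All values of $\pi^+$ are at most $g(n)$. By (7.1) and (7.2), $\pi^+\in H_n$.

Now suppose demands from $H'$ are given off a colour of $\Sigma'$. That colour misses $E$. Replace $\pi_n$ by $\pi_n^+$ for $n\in E$, and apply the thickness of $T$. The resulting node meets the original demands and obeys the restrictions defining $T'$ in that block. Doing this block by block shows that $T'$ is nonempty and $(\Sigma',H')$-thick.

The ultrafilter was used only to make two binary choices. So $q'=(T',\Sigma',H')$ belongs to $Q^{V[G_\gamma]}$, and $(t'_a)_a\in V$. The pair $(q',(t'_a)_a)$ extends $(q,(t_a)_a)$. For $n\in E$ with $k(n)\ge j(a)$, it forces $x_{\alpha,a}|n\in L_n$, and hence $e(n)(x_{\alpha,a}|n)\le g(n)$.

This proves (C), and completes the proofs of Theorems 3 and 1. ∎
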